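\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\qq}{\mathfrak q}
\newcommand{\ee}{\mathfrak e}

\begin{document}
\title{P\'olya's inequality in hyperbolic spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-12mm}

\noindent{\bf Abstract.} P\'olya's lower bound is proved for all Dirichlet
eigenvalues of every open set of finite volume in the hyperbolic space
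$\mathbb H^d$, provided $d$ exceeds an absolute constant. Nothing is assumed about
the boundary or the topology of the set, and the bound contains an additional term
$d^2/8$ due to the curvature. The main step is an estimate for a stratified
Euclidean medium: the number of eigenvalues in an open set does not exceed the
integral over this set of the spectral function of the whole medium.

\section{Introduction}

We study the eigenvalues $\Lambda_1\le\Lambda_2\le\dots$ of the Dirichlet Laplacian
in an open subset $\Omega$ of the hyperbolic space $\mathbb H^d$ of curvature $-1$.
Our purpose is to bound them from below by the leading term of Weyl's formula, that
is, to prove that
\begin{equation}\label{polya}
\Lambda_k\ge\Big(\frac{k}{L_d\vol\Omega}\Big)^{2/d},\qquad k=1,2,\ldots,
\end{equation}
where $(2\pi)^dL_d$ is the volume of the unit ball in $\R^d$.

For Euclidean domains, (\ref{polya}) was conjectured by P\'olya \cite{P54}, who
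proved it for tiling domains \cite{P61}. Berezin \cite{Be} and Li and Yau \cite{LY}
obtained it in the mean, which gives (\ref{polya}) with the factor $d/(d+2)$. Better
factors are found in \cite{Sp} and \cite{WX}, and factors close to one for large
eigenvalues of Lipschitz domains in \cite{JL}. The inequality itself was proved for
certain Cartesian products by Laptev \cite{La}, for balls in \cite{FLPS}, and for
simply connected plane domains by Tang and Wang \cite{TW}.

Less is known in $\mathbb H^d$, where there are no dilations. Berezin's bound was
extended to homogeneous spaces by Strichartz \cite{St}. Ilyin, Laptev and Weinmann
\cite{ILW} proved an inequality of P\'olya type with a non-sharp constant and gave
numerical evidence, for one plane domain, in favour of the sharp one. Geodesic balls
are considered by Dai and Zhao \cite{DZ}. Here we treat arbitrary open sets.

\begin{theorem}\label{T1}
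There exist absolute constants $d_0$ and $C$ with the following property. If
$d\ge d_0$ and $\Omega\subset\mathbb H^d$ is a nonempty open set of finite volume,
then
\begin{equation}\label{main}
\Lambda_k\ge\frac{d^2}{8}+\Big(\frac{k}{L_d\vol\Omega}\Big)^{2/d},\qquad k=1,2,\ldots
\end{equation}
If $\Lambda_k\ge Cd^3$, then $d^2/8$ can be replaced by $(d-1)^2/4$.
\end{theorem}

The number $(d-1)^2/4$ is the bottom of the spectrum of $\mathbb H^d$. We do not
obtain this shift for all $k$, we do not compute $d_0$, and our argument says nothing
about small dimensions.

Let us describe the proof. In the half-space model the problem becomes a Euclidean
one with a potential depending on one coordinate. This potential cannot be frozen,
since the resulting error exceeds the gain from the boundary. We therefore prove an
inequality with no loss in the leading term for any bounded potential of one variable
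(Theorem \ref{T2}). For the zero potential it is the Euclidean inequality
(\ref{polya}) in large dimensions.

A horizontal coordinate is regarded as time, and eigenvalues are counted by means of
a monotone unitary flow. For a large domain, any error proportional to the volume
would exceed the gain from the boundary. Hence all errors are expressed through
commutators with the projector onto a cross-section of the domain. The large
dimension is used twice. It provides a direction along which the cross-sections vary
slowly, and it yields a trace inequality in a cross-section with a negative boundary
term.

Monotone eigenphases and a trace formula are also the basis of \cite{TW}, where a
different, two-dimensional, transport is used. Our counting lemma is a form of the
classical eigenvalue estimate for Volterra operators, see \cite{GK}. The passage to
Riesz means in cross-sections goes back to \cite{La}, and the trace inequality is
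related to the sum rules of Harrell and Stubbe \cite{HS}.

In Sect.~\ref{S2} we formulate Theorem \ref{T2} and Proposition \ref{P1}, which
concerns one cross-section. Auxiliary inequalities are collected in Sect.~\ref{S3}.
Proposition \ref{P1} and Theorem \ref{T2} are proved in Sections \ref{S4} and
\ref{S5}. In Sect.~\ref{S6} we deduce Theorem \ref{T1}.

\section{Eigenvalues in a stratified medium}\label{S2}

\subsection{Statement of the problem}

Let $d=n+2$ and $\lambda=n/2$. We write $x=(y,x')\in\R^d$ with $x'=(z,t)$,
$z\in\R^n$, and denote the variables dual to $y,z,t$ by $p,\xi,p_t$. A dot means
$\partial_y$. Let $U=U(t)$ be real and measurable with $|U|\le U_*$. In
$\HH=L^2(\R^{d-1})$ we introduce the commuting operators
$$
E_0=\lambda+\Delta_z,\qquad \mathcal T=-\partial_t^2-U,\qquad E=E_0-\mathcal T,
$$
and the following functions of $E$:
$$
1_+=1_{E>0},\quad 1_-=1-1_+,\quad \kappa=E_+^{1/2},\quad\kappa_-=E_-^{1/2},\quad
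w=|E|^{-1/4},\quad g=(E+8)_+ .
$$
For a bounded open set $\Omega\subset\R^d$, let $N$ be the number of negative
eigenvalues of the form
$$
\qq[u]=\int\big(|\nabla u|^2-(\lambda+U)|u|^2\big)dx
=\|\dot u\|^2-\int\langle Eu,u\rangle dy,\qquad u\in H^1_0(\Omega).
$$
On the diagonal, the kernel of the projector $1_{p^2<E}$ in $L^2(\R^d)$ equals
$\varrho(t)=\pi^{-1}\kappa(x',x')$. We put
$$
\mathcal K(t,t')=\int|g(z,t;0,t')|^2dz,\qquad
\mathcal V(\Omega)=\iint\mathcal K(t,t')\,|m(t)-m(t')|\,dt\,dt',
$$
where $m(t)$ is the measure of the section of $\Omega$ at the height $t$.

We use two conventions. First, $c$ and $C$ denote positive constants depending only
on $U_*$, and $n$ is large in terms of $U_*$. Other dependences are shown by indices,
and a constant is called absolute if it does not depend on $U_*$ either. Second, all
traces, ranks, dimensions and codimensions, the trace norm $\|\cdot\|_1$, the squared
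Hilbert--Schmidt norm $\|\cdot\|_2^2$, and also $N$, $\varrho$ and $\mathcal K$,
{\em are divided by} $v_n=L_n\lambda^{n/2}$. This does not affect the usual
inequalities between these quantities.

For a function on $\R^d$ or $\R^{d-1}$ we put
$$
\delta(\varphi)=\int|\widehat\varphi(q)|^2\frac{|q|^2}{1+|q|^2}\,dq ,
$$
the Fourier transform being unitary.

\subsection{Formulation of results}

\begin{theorem}\label{T2}
There is an absolute constant $c_0>0$ such that for $d\ge d(U_*)$ and all bounded
open sets $\Omega\subset\R^d$
\begin{equation}\label{strat}
N\le\int_\Omega\varrho\,dx-c_0\mathcal V(\Omega).
\end{equation}
\end{theorem}

The main part of the proof deals with the following objects. Let $Z\subset A$ be
bounded sets in $\R^{d-1}$ and let
$$
\ell=\Per A+\Per Z+|Z|<\infty,\qquad P=1_A,\qquad Q=1-P.
$$
Let $\chi$ be an indicator function such that $S=P-\chi$ satisfies $0\le S\le1_Z$,
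and let $0\le V\le\chi1_Z$. For $0<\varepsilon\le1/4$ we set $R=\varepsilon^{-2}$,
$\sigma=\varepsilon^{20}$ and
\begin{gather*}
e_1=\tfrac12\min((E_--8)_+,R),\qquad e=\min(E_-,8)+e_1,\qquad a=(2V)^{1/2}1_{E>-24},\\
\Gamma=\big(e^{1/2},\,\tfrac12R^{1/2}S1_{E>-R-8}\big):\HH\to\HH^2,\qquad
\NN_r=(1-r1_-)^{-1/2},\\
\mathcal F=\kappa^2+a^*a-(1-\sigma)\Gamma^*\Gamma .
\end{gather*}
Put $u_0=1_{E\le-24}u$ and $u_1=1_{E\le-R-8}u$. Then $E_-\ge e+e_1$ and
\begin{equation}\label{e1}
\langle e_1u,u\rangle\ge4\|u_0\|^2+\tfrac R4\|u_1\|^2 .
\end{equation}
If $u=\chi u$, then $\|S(u-u_1)\|\le\|u_1\|$. Since also
$\langle Vu,u\rangle\le\|au\|^2+2\|u_0\|^2$, we get
\begin{equation}\label{forward}
\langle(E+V)u,u\rangle+\sigma\|\kappa_-u\|^2\le\langle\mathcal Fu,u\rangle
\quad\text{for }u=\chi u\in H^1(\R^{d-1}).
\end{equation}

\begin{prop}\label{P1}
For $n\ge n(\varepsilon,U_*)$ there exist an orthogonal projector $\Pi$ in $\HH^2$,
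bounded operators $\LL\ge C_\varepsilon^{-1}$ and $B\ge0$ in $\HH^3$, and an operator
$\RR_0=1_-\RR_01_-\ge0$ with the following properties. Let
$J=(\kappa^{1/2},\Pi\Gamma)$ and $\Xi=\NN_\sigma PJ^*$. Then for $u=Pu$ and
$v=\LL^{1/2}Ju$
\begin{equation}\label{p1a}
\langle\mathcal Fu,u\rangle\le\|\Xi\LL^{1/2}v\|^2+\langle Bv,v\rangle+\langle\RR_0u,u\rangle .
\end{equation}
Moreover,
\begin{gather}
\|\Xi\LL^{1/2}\|_2^2+\tr B\le\tr\chi\kappa-c_1\|[g,\chi]\|_2^2+C\int V
+o_\varepsilon(1)\ell,\label{p1b}\\
\|w\RR_0w\|_1\le C\sigma^2\ell,\qquad\rank\Pi\le C_\varepsilon\ell,\qquad
\|\log\LL\|_1\le C_\varepsilon\ell\log^3n .\label{p1c}
\end{gather}
Here $c_1>0$ is absolute, and $o_\varepsilon(1)$ depends only on $\varepsilon$ and
$U_*$ and tends to zero with $\varepsilon$.
\end{prop}

\section{Some inequalities}\label{S3}

\subsection{Two counting lemmas}

\begin{lem}\label{L1}
Let $\Xi(y)$ and $B(y)\ge0$ be measurable operator functions on a bounded interval
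$I$. Suppose that a linear map assigns to each element $u$ of a finite dimensional
space $X$ vector functions $v\in H^1_0(I)$ and $\omega\in L^2(I)$ such that
$$
\dot v=\Xi^*\omega,\qquad
\|\omega\|^2<\int\big(\|\Xi v\|^2+\langle Bv,v\rangle\big)dy\quad\text{for }u\ne0 .
$$
Then $\pi\dim X\le\int(\|\Xi\|_2^2+\tr B)\,dy$.
\end{lem}

\begin{proof}
We may omit the factor $v_n$. Replacing $\Xi$ by $(\Xi,B^{1/2})$ and $\omega$ by
$(\omega,0)$, we assume that $B=0$. The strict inequality survives if $v$ and $\Xi$
are replaced by $\Pi v$ and $\Xi\Pi$, where $\Pi$ is a sufficiently large projector
of finite rank. So let $v$ take values in a finite dimensional space.

For $0<\theta<2\pi$, let $D_\theta=-i\partial_y$ on $I=(y_0,y_1)$ with the condition
$v(y_1)=e^{i\theta}v(y_0)$. The operator $\Xi D_\theta^{-1}\Xi^*$ is compact and
self-adjoint, and it maps $\omega$ to $i\Xi v$. Hence it has at least $\dim X$
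eigenvalues $1/r$ with $|r|<1$. For each of them, $e^{i\theta}$ is an eigenvalue, of
at least the same multiplicity, of the unitary monodromy matrix $M(r)$ of the system
$\dot v=ir\Xi^*\Xi v$. The matrix $-iM^{-1}\partial_rM$ is nonnegative and has the
trace $\int\|\Xi\|_2^2dy$. Thus the eigenphases of $M$ do not decrease, and their
total increment on $(-1,1)$ is $2\int\|\Xi\|_2^2dy$. It remains to average over
$\theta$.
\end{proof}

The next lemma is of Bargmann type \cite{Ba}. We put
$\ee[u]=\|1_-\dot u\|^2+\|\kappa_-u\|^2$.

\begin{lem}\label{L2}
Let $\RR(y)$ be self-adjoint, $r=\int\|w\RR w\|_1dy<\infty$, $s>0$ and
$B=2\cdot1_+|w\RR w|1_+$. On a subspace of $H^1(\R^d)$ of codimension at most $r/s$,
$$
\int\langle\RR u,u\rangle dy\le s\,\ee[u]+\int\langle B\kappa^{1/2}u,\kappa^{1/2}u\rangle dy .
$$
\end{lem}

\begin{proof}
Since $w^{-1}u=\kappa^{1/2}u+\kappa_-^{1/2}u$, it suffices to estimate
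$2\||w\RR w|^{1/2}\kappa_-^{1/2}u\|^2$. Integration in $p$ shows that the operator
$2^{1/2}|w\RR w|^{1/2}\kappa_-^{1/2}(p^2+\kappa_-^2)^{-1/2}$ in $L^2(\R^d)$ has
squared Hilbert--Schmidt norm at most $r$. Hence at most $r/s$ of its singular values
exceed $s^{1/2}$.
\end{proof}

\subsection{Estimates of kernels}

Let $\mu$ be the Lebesgue measure in $\xi$ divided by the volume of the ball
$|\xi|^2<\lambda$, and let $\theta$ be the component of $\xi$ in a fixed direction.
With respect to $\mu$, the pair $(E_0,\theta)$ has the density
\begin{equation}\label{dens}
c_n\big(1-(E_0+\theta^2)/\lambda\big)_+^{\lambda-3/2}\le Ce^{-E_0-\theta^2},
\qquad c_n\to\pi^{-1/2}.
\end{equation}
A shift of $\xi$ by a vector $q_z$ in this direction transforms $E_0$ into
$E_0'=E_0-2\theta|q_z|-|q_z|^2$, and
\begin{equation}\label{mid}
E_0+\theta^2=\tfrac12(E_0+E_0')+(\theta+|q_z|/2)^2+|q_z|^2/4 .
\end{equation}

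For $h=h(E)$ we put $[h]^2=\int|h|^2e^{-E}dE$. A function $h(E,E_0)$ will be called
{\em admissible} if it is polynomially bounded and vanishes for large negative $E$.
Constants in estimates involving such a function depend on these bounds. Note that
$E\le E_0+U_*$.

{\em Values at a point.} The operator $e^{-\mathcal T/4}$ maps $L^2(\R)$ into
$H^2(\R)$ with norm at most $C$. Hence the spectral measures of $\mathcal T$
corresponding to the functionals $u(t)$ and $u'(t)$ integrate $e^{-\tau/2}$ to at most
$C$. By (\ref{dens}), for every $x'$ and every unit vector ${\bf e}$,
\begin{equation}\label{point}
|(hu)(x')|^2+|\partial_{\bf e}(hu)(x')|^2\le Cv_n[h]^2\|u\|^2 .
\end{equation}
The same holds for admissible $h$ with a constant in place of $[h]$. In particular,
$\|\varphi h\|_2\le C[h]\|\varphi\|_{L^2}$ for a function $\varphi(x')$.

{\em Comparison with a Fourier multiplier.} Since $1+p_t^2=1+U+E_0-E$, an admissible
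$h$ can be written as $Yh_0$ and as $h_0Y$, where the operators $Y$ are uniformly
bounded and
\begin{equation}\label{h0}
h_0=1_{E_0>-j}(1+|E_0|)^j(1+p_t^2)^{-1}
\end{equation}
with some $j$. Using (\ref{dens}) and (\ref{mid}), we obtain
\begin{equation}\label{sand}
\|h\varphi h\|_2^2\le C\int|\widehat\varphi|^2e^{-|q_z|^2/4}(1+q_t^2)^{-2}dq'
\le C\int\frac{|\widehat\varphi|^2dq'}{1+|q'|^2} .
\end{equation}

{\em Commutators.} For a real $\varphi$, define the symmetric measure $\nu_\varphi$ on
pairs $(E,E_0)$, $(E',E_0')$ of points of the joint spectrum by
$\nu_\varphi(I\times I')=\|1_I\varphi1_{I'}\|_2^2$. Then
\begin{equation}\label{nu}
\int\min\Big(1,\frac{(E-E')^2}{s^2}\Big)|h(E')|^2d\nu_\varphi\le
C[h]^2\int|\widehat\varphi|^2\min\Big(1,\frac{|q'|^2+|q'|^4}{s^2}\Big)dq'.
\end{equation}
Indeed, we split $\varphi$ into two parts according to whether $|q'|^2+|q'|^4>s^2$ or
not. We apply (\ref{point}) to $\varphi h$ for the first part and to
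$[E,\varphi]h=(2\nabla\varphi\cdot\nabla+\Delta\varphi)h$ for the second one. The same
argument works for $E_0-E_0'$ and for admissible $h$. Taking $s=1$, we get
\begin{equation}\label{comm}
\|[h,\varphi]\|_2^2+\|h_1[h,\varphi]\|_2^2+\|h_1[E_0,\varphi]h_1\|_2^2\le C\delta(\varphi),
\end{equation}
if $h$ and $h_1$ are admissible and $h$ is locally Lipschitz with admissible gradient.

\begin{lem}\label{L3}
We have $c\le\varrho\le C$. For the indicator $\chi$ of a bounded set,
$$
\|\chi1_+\|_2^2\ge c\int\chi,\qquad c\,\delta(\chi)\le\|[g,\chi]\|_2^2\le C\delta(\chi).
$$
\end{lem}

\begin{proof}
The upper bounds have been proved. The value $e^{-r\mathcal T}(t,t)$ lies between
$e^{\mp rU_*}(4\pi r)^{-1/2}$. Therefore the spectral measure of $\mathcal T$ at $t$
has mass at least $1$ below some $\tau_0=\tau_0(U_*)$. Together with (\ref{dens}),
this gives the first two lower bounds.

Let $G(\xi)$ be the kernel of $(E_0+8-\mathcal T)_+$ at $(t,t')$. By the above and the
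bound for the derivative in $t'$,
\begin{equation}\label{G}
G\ge1\quad\text{for }\tau_0\le E_0\le\tau_0+1,\quad|t-t'|\le c.
\end{equation}
Put $k(q_z)=\int G(\xi)G(\xi+q_z)d\mu$. If $\alpha$ and $\alpha'$ are the Fourier
transforms in $z$ of $\chi(\cdot,t)$ and $\chi(\cdot,t')$, then
$$
2\|[g,\chi]\|_2^2=\iiint\big((k(0)+k(q_z))|\alpha-\alpha'|^2
+(k(0)-k(q_z))|\alpha+\alpha'|^2\big)dq_z\,dt\,dt' .
$$
For $|t-t'|\le c$, (\ref{dens}), (\ref{mid}) and (\ref{G}) give $k(0)\ge c$,
$|k(q_z)|\le Ce^{-|q_z|^2/4}$ and $k(0)-k(q_z)\le C|q_z|^2$. By the triangle inequality
in $L^2(\mu)$, we have $k(0)-k(2jq_z)\le4j^2(k(0)\pm k(q_z))$ for $j=1,2,\ldots$ Hence
$k(0)+k(q_z)\ge c$ and $k(0)-k(q_z)\ge c\min(1,|q_z|^2)$. Plancherel's formula in $t$
completes the proof.
\end{proof}

\subsection{Sets of finite perimeter}

A family of operators $Y$ depending on $n$, $U$ and the objects in Proposition
\ref{P1} will be called {\em tight} if for each $\eta>0$ there are a number $K$,
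common to the whole family, and operators $Y_0$ such that
$$
\rank Y_0\le K\ell,\qquad\|Y_0\|\le K,\qquad\|Y-Y_0\|_2^2\le\eta\ell .
$$
Tightness is preserved under addition and under multiplication by uniformly bounded
operators. It follows from the bounds $\|Y\|\le C$ and $\|Y\|_1\le C\ell$, and it
implies $\|Y\|_2^2\le C\ell$.

\begin{lem}\label{L4}
{\rm (i)} The operators $[\kappa^j,P]$ for $j=\frac12,1,2$, the operator
$[\kappa,P]w(1+\kappa)$, and $1_Zh(E)$ for a fixed $h$ with $[h]<\infty$ are tight.

{\rm (ii)} For $0<s<1/2$,
$$
\|[\kappa,P]w1_{-s\le E<0}\|_2^2\le Cs^{1/6}\ell,\quad
\|[\kappa,P]\min(1,|E|)^{-1/2}1_{E<-s}\|_2^2\le C\ell\log^2s .
$$

{\rm (iii)} $\tr\min(P\kappa P,r)\le\tr P\min(\kappa,r)+o_r(1)\ell$ as $r\to0$.
\end{lem}

\begin{proof}
Averaging the inequality
$\|P(\cdot+h)-P\|_{L^2}^2\le\int_{\partial^*A}|h\cdot{\bf n}|$ over a Gaussian vector
$h$, we get $\int_{|q'|>r}|\widehat P|^2\le C\ell/r$. Thus (\ref{nu}) gives, for
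$\nu=\nu_P$ and likewise for $1_Z$,
\begin{equation}\label{nuP}
\int_{|E-E'|\ge s}|h(E')|^2d\nu\le C\ell\,(s^{-1}+s^{-1/2})[h]^2 .
\end{equation}

(i) The squared Hilbert--Schmidt norms of the commutators are the integrals with
respect to $\nu$ of the squares of their symbols $\kappa^j-\kappa'^j$ and
$(\kappa-\kappa')w'(1+\kappa')$, where a prime means the value at $E'$. We have
\begin{equation}\label{hold}
|\kappa^j-\kappa'^j|\le\min\big(|E-E'|^{j/2},\,|E-E'|\,|E'|^{j/2-1}\big).
\end{equation}
Summing (\ref{nuP}) over dyadic $s$, we obtain
\begin{equation}\label{near}
\int_{|E-E'|\le1}(\kappa-\kappa')^2|h(E')|^2d\nu\le
C\ell\int_{-1}^\infty|h|^2\log(2+|E|^{-1})e^{-E}dE .
\end{equation}
For $j=\frac12$ and $j=2$ the logarithm is replaced by $1+|E|^{-1/2}$. For $|E-E'|>1$,
each squared symbol is at most $h(E)^2+h(E')^2$ with
$h=C(1+\kappa^6+w^{3/2})1_{E>-1}$, and (\ref{nuP}) applies again.

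These convergent majorants, together with (\ref{nuP}) for large $s$, allow us to
restrict each symbol to a fixed compact set not meeting the diagonal and the axes,
with an error at most $\eta\ell$. On this set we approximate it uniformly by a step
function. It remains to consider $1_IP1_{I'}$, where $I$ and $I'$ are bounded
intervals of values of $E$ and $\inf I>\sup I'$. Green's formula represents $[E,P]$ as
an integral over $\partial^*A$ of products of values and normal derivatives. Hence
$\|1_I[E,P]1_{I'}\|_1\le C_{I,I'}\ell$ by (\ref{point}). Since
$$
1_IP1_{I'}=\int_0^\infty e^{-rE}1_I[E,P]1_{I'}e^{rE}dr,
$$
this operator is tight.

For $1_Zh$ we may assume, by (\ref{point}), that $h$ is bounded and has compact
support. Then $1_{E<-r}1_Zh$ is small for large $r$ by (\ref{nuP}), whereas
$\|1_{E\ge-r}1_Zh\|_1\le C_r|Z|$.

(ii) For $|E-E'|\le1$ we use (\ref{near}). For $|E-E'|>1$ we use (\ref{nuP}), together
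with H\"older's inequality with the exponents $3$ and $3/2$ in the first estimate. In
the second one we use that $E/|E'|\le2|\log s|/|E'|+s^{-1}E1_{E>2|\log s|}$ for
$|E'|\ge s$.

(iii) Let $\Pi_0\le1_-$ be a projector of finite rank and let
$Y=P(1_{\kappa>r}+\Pi_0)P$. Since $0\le Y\le1$, the left-hand side does not exceed
$\tr P\kappa P(1-Y)+r\tr Y$, which is at most
$$
\tr P\min(\kappa,r)+\int_{0<\kappa'\le r<\kappa}(\kappa-\kappa')d\nu
+\|\kappa^{1/2}P(1_--\Pi_0)\|_2^2+r\rank\Pi_0 .
$$
By (\ref{nuP}) and (\ref{hold}), the part $E-E'\le1$ of the integral is at most
$$
C\ell\int_0^{r^2}E^{-1/2}\log\frac{2r^2}{r^2-E}\,dE=C'r\ell .
$$
The other part is at most $Cr\ell$ by Cauchy's inequality. The last two terms are
$o_r(1)\ell$ for a suitable $\Pi_0$, because $\kappa^{1/2}P1_-=[\kappa^{1/2},P]1_-$ is
tight.
\end{proof}

\subsection{A trace inequality}

We fix a smooth nondecreasing function $\zeta$ equal to $0$ on $[0,1]$ and to $1$ on
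$[2,\infty)$, and put
$$
f(x)=\int_0^{\sqrt{x_+}}\zeta(r/\varepsilon)\,dr .
$$

\begin{lem}\label{L5}
Let $\chi$ be the indicator of a bounded set, $\phi\ge0$, $\chi\le\phi^2\le2\chi$ and
$\GG=\phi g\phi$. For $n\ge n(\varepsilon,U_*)$,
$$
\tr f(\GG-8)\le\tr\chi f(E)-c_1\|[g,\chi]\|_2^2+C\int(\phi^2-\chi),
$$
where $c_1>0$ is absolute.
\end{lem}

\begin{proof}
Let $c_*=\frac12\int_0^\infty f(x-8)e^{-x}dx$; this number lies between two positive
absolute constants. Put
$$
f_*(x)=f(x-8)-c_*x^2,\qquad F(x)=\int_0^\infty f_*(x+s)e^{-s}ds,\qquad F_1(x)=F(x)/x .
$$
Then $F-F'=f_*$, and $F=2c_*(e^x-1-x-x^2/2)$ on $[0,8]$. Since
$0\le f'(x)\le x^{-1/2}$, we have $-2c_*(x+1)\le F'\le C$ for $x\ge8$. Consequently,
\begin{equation}\label{F}
|F'(x)|\le Cx,\qquad -F'(x)\le c_*x^2/3\quad\text{for }x\ge0 .
\end{equation}
The functions $F''$, $F'''$, $F_1'$, $F_1''$ and $F_1'''$ are bounded by
$C_\varepsilon$.

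We write $\rho=\phi^2$, $r=\int(\rho-\chi)$, $D=\delta(\chi)+r$ and $1_g=1_{E>-8}$.
Constants in $O(\cdot)$ may depend on $\varepsilon$. We have $\delta(\rho)\le2D$. The
operator
$$
Y=g\phi-\phi\GG=(1-\rho)g\phi=[g,\rho]\phi+g(1-\rho)\phi
$$
satisfies $\|Y\|_2^2+\||E_0|^{1/2}1_gY\|_2^2\le CD$ by (\ref{point}) and (\ref{comm}).

{\em A sum rule.} Let $A_i=\phi\xi_i1_g\phi$ and $B_i=\phi\xi_ig\phi$. The trace of
$F_1(\GG)B_i$ does not change when $\xi_i$ is shifted, since the shift is a
conjugation commuting with $\phi$. Both factors are differentiable with respect to the
shift in the Hilbert--Schmidt norm. In an eigenbasis of $\GG$, the derivative of
$F_1(\GG)$ is obtained by multiplying the entries of $-2A_i$ by the divided
differences of $F_1$, see \cite{BS}. These differ from $\frac12(F_1'(x)+F_1'(x'))$ by
$O((x-x')^2)$. Summing over $i$, we find that
\begin{equation}\label{ward0}
\tr F_1(\GG)\phi(ng-2|\xi|^21_g)\phi=2\re\sum_i\tr F_1'(\GG)A_iB_i+O(n^{1/2}D).
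\end{equation}
The error here is estimated by $\sum\|[A_i,\GG]\|_2\|[B_i,\GG]\|_2$. We have used that
$$
[A_i,\GG]=Y^*\xi_i1_g\phi-\phi\xi_i1_gY,\qquad[B_i,\GG]=\phi g[\xi_i,\rho]g\phi,
$$
whence $\sum\|[A_i,\GG]\|_2^2\le CnD$ and, by (\ref{sand}),
$\sum\|[B_i,\GG]\|_2^2\le CD$.

Next, $\sum A_iB_i=\phi|\xi|^21_g\phi\,\GG+\phi Y_1g\phi$, where
$Y_1=\frac121_g([E_0,\rho]+\Delta_z\rho)1_g$. By (\ref{sand}) and (\ref{comm}),
$\|Y_1g\|_2^2\le CD$. Since $F_1'$ is Lipschitz,
$\|\phi F_1'(\GG)-F_1'(g)\phi\|_2=O(\|Y\|_2)$, see \cite{BS}. Therefore, with
$h=gF_1'(g)$,
$$
\tr F_1'(\GG)\phi Y_1g\phi=\tr Y_1h\rho+O(D).
$$
By the symmetry of $\nu_\rho$ and integration by parts,
$$
\tr Y_1h\rho=\frac14\int_{E,E'>-8}(E_0-E_0')(h(E')-h(E))\,d\nu_\rho
-\frac12\sum_i\tr1_g(\partial_{z_i}\rho)h(\partial_{z_i}\rho)=O(D).
$$
As $F'=F_1+xF_1'$ and $|\xi|^2=\lambda-E_0$, relation (\ref{ward0}) becomes
\begin{equation}\label{ward}
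\tr F(\GG)=\tr F'(\GG)\phi(1-E_0/\lambda)1_g\phi+O(n^{-1/2}D).
\end{equation}

{\em The term containing $E_0$.} If $\GG u=xu$, then $(g-x)\phi u=Yu$. We expand
$F'(x)$ by Taylor's formula at $g$ and sum over an eigenbasis. With $h=E_0F''(g)$ this
gives
$$
\tr F'(\GG)\phi E_01_g\phi=\tr\rho E_0F'(g)-\tr\rho h(1-\rho)g
+O(\||E_0|^{1/2}1_gY\|_2^2).
$$
The second trace on the right equals $\tr(\rho-\rho^2)hg+\frac12\tr[h,\rho]^*[g,\rho]$.
It is $O(D)$ by (\ref{comm}), since $F''(0)=0$. Integration by parts in $\xi$ shows
that $\tr\chi f_*(g)=-\lambda^{-1}\tr\chi E_0F'(g)$. Hence (\ref{ward}) implies
$$
\tr f_*(\GG)=\tr\chi f_*(g)-\tr F'(\GG)\big(\chi-\rho+\phi(1-1_g)\phi\big)+O(n^{-1/2}D).
$$
By (\ref{F}) and the identity $(1-1_g)\phi\GG=-(1-1_g)Y$, the middle term, taken with
its sign, is at most $Cr+c_*\|Y\|_2^2/3$.

Finally, for $Y_0=(1-\chi)g\chi$ we have $2\|Y_0\|_2^2=\|[g,\chi]\|_2^2$ and
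$$
\|Y\|_2^2\le2\|Y_0\|_2^2+Cr,\qquad\tr\GG^2\le\tr\chi g^2-\|Y_0\|_2^2+Cr .
$$
Thus $\tr f(\GG-8)\le\tr\chi f(E)-c_*\|[g,\chi]\|_2^2/6+Cr+O(n^{-1/2}D)$. The last term
is absorbed by means of Lemma \ref{L3}.
\end{proof}

\section{Proof of Proposition \protect\ref{P1}}\label{S4}

\subsection{A finite rank reduction}

Let $b=(Q\kappa P,a)$, where $Q\kappa P=Q[\kappa,P]$. For $u=Pu$ we have
$\|\kappa u\|^2+\|au\|^2=\|P\kappa u\|^2+\|bu\|^2$. Put $s=\sigma^{18}$ and
$b_1=bw1_+$, and define $b_2$ on $\HH^2$ by $b_2(v,v')=be^{-1/2}1_{E<-s}v$. Then
$$
b=b_1\kappa^{1/2}+b1_{-s\le E<0}+b_2\Gamma .
$$
By Lemma \ref{L4} and (\ref{point}), $b_1(1+\kappa)$ is tight uniformly in
$\varepsilon$, $b_2$ is tight for each $\varepsilon$, and
$\|b_2\|_2^2\le C\ell\log^2\varepsilon$.

We choose a block diagonal projector $\Pi$ of rank at most $C_\varepsilon\ell$ such
that $r_2=b1_{-s\le E<0}+b_2(1-\Pi)\Gamma$ satisfies
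$$
\|r_2\|_2^2+\|r_2w\|_2^2\le C\sigma^3\ell .
$$
This requires only that $\|b_2(1-\Pi)\|_2$ be small. One more requirement on $\Pi$ will
be imposed in Sect.~\ref{S42}. Note that $r_2=r_21_-$, and put
$\RR_0=4\sigma^{-1}r_2^*r_2$.

Next, let $0<\eta\le\sigma^2$; this number will be fixed after $\Pi$. We write
$b_1=\beta_1+r_1$, where
$$
\rank\beta_1\le C_\eta\ell,\qquad\|\beta_1\|\le C_\eta,\qquad
\|r_1(1+\kappa)\|_2^2\le\eta\ell .
$$
For $v=(v_1,v_2)\in\HH\oplus\HH^2$ let $\Pi v=\Pi v_2$ and
$$
\beta v=\beta_1v_1+b_2\Pi v,\qquad\Xi_1=\NN_\sigma P\kappa^{1/2},\qquad
\mathcal Av=\big(\Xi_1v_1,(1+\sigma)^{1/2}\beta v\big).
$$
Since $b=\beta J+r_1\kappa^{1/2}+r_2$, we get for $u=Pu$ and $v=Ju$
\begin{equation}\label{red}
\langle\mathcal Fu,u\rangle\le\|\mathcal Av\|^2-(1-\sigma)\|\Pi v\|^2
+4\sigma^{-1}\|r_1v_1\|^2+\langle\RR_0u,u\rangle .
\end{equation}

\subsection{Estimate of a Riesz mean}\label{S42}

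Let $\hh=\Xi(\mathcal A^*\mathcal A-(1-2\sigma)\Pi)\Xi^*$. Here we show that
\begin{equation}\label{riesz}
\tr\hh_+^{1/2}\le\tr\chi\kappa-c_1\|[g,\chi]\|_2^2+C\int V+o_\varepsilon(1)\ell .
\end{equation}
We split $x_+^{1/2}$ into $f(x)$ and $x_+^{1/2}-f(x)$. The second function is an
average of $\min(x_+^{1/2},r)$ over $\varepsilon\le r\le2\varepsilon$.

{\em Small eigenvalues.} With $Y=\Xi_1^*\Xi_1+3\beta_1^*\beta_1$ we have
$$
\mathcal A^*\mathcal A-(1-2\sigma)\Pi\le Y\oplus\Pi(3b_2^*b_2-\tfrac12)\Pi .
$$
The second block has at most $6\|b_2\|_2^2$ positive eigenvalues. The nonzero
eigenvalues of $\Xi_1Y\Xi_1^*$ are those of $Y^{1/2}\Xi_1^*\Xi_1Y^{1/2}\le Y^2$. Hence
$$
\tr\min(\hh_+^{1/2},r)\le\tr\min(Y,r)+Cr\ell\log^2\varepsilon .
$$
The functional $\tr\min(\cdot,r)$ is subadditive on nonnegative operators \cite{Ro}.
The operator $\Xi_1^*\Xi_1-\kappa^{1/2}P\kappa^{1/2}$ is nonnegative with trace at most
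$C\sigma\ell$. Since $b_1$ is tight,
$\tr\min(3\beta_1^*\beta_1,r)=o_\varepsilon(1)\ell$. Using Lemma \ref{L4}(iii) and
$\int S\le\ell$, we arrive at
\begin{equation}\label{low}
\tr\big(\hh_+^{1/2}-f(\hh)\big)\le\tr\chi(\kappa-f(E))+o_\varepsilon(1)\ell .
\end{equation}

{\em Removal of $\sigma$ and $\Pi$.} For $0\le r\le\sigma$ and an operator
$0\le\Theta\le1$ we put
$$
\hh(r,\Theta)=\NN_rP(\kappa^2+a^*a-\Gamma^*\Theta\Gamma)P\NN_r .
$$
This operator is bounded and its positive part is compact. The bounds
$\|\beta J-b\|_2^2\le C\sigma^2\ell$ and $\|1_-P\kappa\|_2^2+\|b\|_2^2\le C\ell$ give
$\|\hh-\hh(\sigma,(1-2\sigma)\Pi)\|_1\le C\sigma\ell$. As $0\le f'\le\varepsilon^{-1}$,
the traces of $f$ of these two operators differ by at most $C\varepsilon\ell$.

Let $\mathcal E$ be the spectral projector of $\hh(r,\Theta)$ for
$[\varepsilon^2,\infty)$, and let
$$
Y=\Gamma P\NN_r\mathcal E,\qquad\mathcal X=\Gamma P\NN_r^2P\Gamma^*,\qquad
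G=\Gamma P\NN_r^2P(\kappa^2+a^*a).
$$
We have $\|\mathcal X\|\le C\varepsilon^{-2}$ and
$\Gamma P\kappa^2=\Gamma[P,\kappa^2]+(0,\frac12R^{1/2}S\kappa^2P)$. Lemma \ref{L4} shows
that $\|G\|_2\le C\varepsilon^{-1}\ell^{1/2}$ and that $G$ is tight for each
$\varepsilon$. The identity $\mathcal X\Theta Y+Y\hh(r,\Theta)=GP\NN_r\mathcal E$ yields
\begin{equation}\label{syl}
Y=\int_0^\infty e^{-\tau\mathcal X\Theta}GP\NN_r\mathcal Ee^{-\tau\hh(r,\Theta)}d\tau .
\end{equation}
Here $\|e^{-\tau\mathcal X\Theta}\|\le1+\tau\|\mathcal X\|$, because the derivative of
this exponential is
$-\mathcal X\Theta^{1/2}\exp(-\tau\Theta^{1/2}\mathcal X\Theta^{1/2})\Theta^{1/2}$.
Consequently,
$$
\|Y\|_2\le C\varepsilon^{-7}\ell^{1/2},\qquad
\|1_-\hh(r,\Theta)\mathcal E\|_2\le C\varepsilon^{-8}\ell^{1/2}.
$$
Since $xf'(x)\le\varepsilon^{-3}x^2$, it follows that
$$
|\partial_r\tr f(\hh(r,(1-2r)\Pi))|\le C\varepsilon^{-19}\ell .
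$$
So we may pass from $\hh(\sigma,(1-2\sigma)\Pi)$ to $\hh(0,\Pi)$ with the error
$C\varepsilon\ell$.

Now let $r=0$ and $\Theta=\Pi+\theta(1-\Pi)$, $0\le\theta\le1$. Then
$$
|\partial_\theta\tr f(\hh(0,\Theta))|\le\varepsilon^{-1}\|(1-\Pi)Y\|_2^2 .
$$
Let $G_0$ be a finite rank approximation of $G$ from the definition of tightness. We
require that the range of $\Pi$ contain the ranges of $\mathcal X^jG_0$ for
$j\le j_0$. Then $(\mathcal X\Theta)^jG_0=\mathcal X^jG_0$ for these $j$, and
$$
\|(1-\Pi)e^{-\tau\mathcal X\Theta}G_0\|_2\le\|G_0\|_2\sum_{j>j_0}(\tau\|\mathcal X\|)^j/j!\,.
$$
We choose first $G_0$ and then $j_0$, with bounds depending only on $\varepsilon$ and
$U_*$. By (\ref{syl}) and dominated convergence, we get
$\|(1-\Pi)Y\|_2^2\le\varepsilon^2\ell$. This fixes $\Pi$ and proves that
$$
\tr f(\hh)\le\tr f(\hh(0,1))+C\varepsilon\ell .
$$

{\em Comparison with $\GG$.} In the notation of (\ref{e1}),
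$$
\|au\|^2\le4\langle Vu,u\rangle+4\|u_0\|^2,\qquad
\tfrac R8\|Su\|^2\le\tfrac R4\|S(u-u_1)\|^2+\tfrac R4\|u_1\|^2 .
$$
Therefore (\ref{e1}) and Cauchy's inequality give, on the range of $P$,
$$
\hh(0,1)\le g-8+4V-\tfrac R8S\le\chi g\chi-8+4V+\tfrac8RgSg .
$$
The last term has trace at most $C\varepsilon^2\ell$, so it changes $\tr f$ by at most
$C\varepsilon\ell$. Let $\phi^2=\chi/(1-V/2)$. The substitution
$u\mapsto(1-V/2)^{1/2}u$ and the minimax principle show that the positive eigenvalues
of $\chi g\chi-8+4V$ do not exceed those of $\GG-8$. Now Lemma \ref{L5} and
(\ref{low}) imply (\ref{riesz}).

\subsection{Construction of $\LL$}

We use Douglas' lemma \cite{Do}: if $Y_1^*Y_1\le Y_2^*Y_2$, then $Y_1=KY_2$ with a
contraction $K$. Since
$\Xi\mathcal A^*\mathcal A\Xi^*\le\hh_++(1-2\sigma)\Xi\Pi\Xi^*$, it gives
$$
\mathcal A\Xi^*=K_1\hh_+^{1/2}+(1-\sigma)^{1/2}K\Pi\Xi^*,\qquad
K_1K_1^*+KK^*\le1,\quad\|K\|^2\le1-\sigma,
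$$
with $K=K\Pi$. Put $\mathcal A_1=(1-KK^*)^{-1/2}(\mathcal A-(1-\sigma)^{1/2}K\Pi)$. Then
\begin{equation}\label{pos}
\|\mathcal Av\|^2-(1-\sigma)\|\Pi v\|^2\le\|\mathcal A_1v\|^2,\qquad
\|\mathcal A_1\Xi^*\|_1\le\tr\hh_+^{1/2}.
\end{equation}

Let $\rho_1=\Xi^*\Xi$ and $\rho_2=\mathcal A_1^*\mathcal A_1+\tau\Pi$. We choose
$\tau\in(0,1)$, depending on $\varepsilon$ but not on $\eta$, so that
$\tau^{1/2}\|\Pi\Xi^*\|_1\le\varepsilon\ell$. Then
\begin{equation}\label{fid}
\|\rho_2^{1/2}\Xi^*\|_1\le\tr\hh_+^{1/2}+\varepsilon\ell .
\end{equation}
From $\|\Xi v\|^2\le2\|\mathcal Av\|^2+CR\|\Pi v\|^2$ and (\ref{pos}) we get
$\rho_2\ge c_\varepsilon^2\rho_1$, where $c_\varepsilon\le1$ does not depend on $\eta$.
Now we fix $\eta=c_\varepsilon\sigma^2$. Then the rank $k$ of $\rho_2-\rho_1$ is at most
$C_\varepsilon\ell$, and $\|\rho_1\|,\|\rho_2\|\le n^2$ for large $n$.

With $\tilde\rho_j=\rho_j+n^{-3}$ we define
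$$
\LL=\tilde\rho_1^{-1/2}\big(\tilde\rho_1^{1/2}\tilde\rho_2\tilde\rho_1^{1/2}\big)^{1/2}
\tilde\rho_1^{-1/2},\quad\text{so that}\quad
\LL\rho_1\LL=\rho_2+n^{-3}(1-\LL^2).
$$
Operator monotonicity of the square root gives $c_\varepsilon\le\LL\le2n^{5/2}$.

By Newman's theorem \cite{Ne}, for $j\ge5$ there is a rational function of degree at
most $j$ which differs from $x^{1/2}$ on $[0,1]$ by at most $3e^{-\sqrt j}$. Its values
at two operators whose difference has rank $k$ differ by an operator of rank at most
$jk$. We apply this, after scaling, to
$\tilde\rho_1^{1/2}\tilde\rho_2\tilde\rho_1^{1/2}$ and $\tilde\rho_1^2$. Thus $\LL-1$
lies within $Cn^5e^{-\sqrt j}$ of an operator of rank at most $jk$, and
$$
\tr\min(1,|\LL-1|^{1/2})\le Ck\log^2n .
$$
This completes the proof of (\ref{p1c}).

Inequality (\ref{p1a}) follows from (\ref{red}) and (\ref{pos}) with
$$
B=n^{-3}(\LL-\LL^{-1})_++4\sigma^{-1}\LL^{-1/2}(r_1^*r_1\oplus0)\LL^{-1/2},
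$$
and $\tr B\le Ckn^{-1/2}\log^2n+4\sigma\ell$. Finally,
$(\Xi\LL\Xi^*)^2=\Xi\LL\rho_1\LL\Xi^*$. Therefore
$$
\|\Xi\LL^{1/2}\|_2^2\le\|\rho_2^{1/2}\Xi^*\|_1+n^{-3/2}\|(1-\LL^2)_+^{1/2}\Xi^*\|_1 ,
$$
and the last term is at most $Ckn^{-1/2}\log^2n$. For large $n$, (\ref{p1b}) follows
from (\ref{fid}) and (\ref{riesz}). Proposition \ref{P1} is proved.

\section{Proof of Theorem \protect\ref{T2}}\label{S5}

\subsection{Decomposition of the domain}

Let $\chi=1_\Omega$, $\delta=\delta(\chi)$ and $\psi=e^{\Delta/2}\chi$. Then
$\|\chi-\psi\|_{L^1}=2\int\chi(1-\psi)\le C\delta$. We put
$\varsigma=\Phi^{-1}(\psi)$, where $\Phi$ is the standard normal distribution function.
The function $\varsigma$ is $1$-Lipschitz (cf.\ \cite{BL}), since among sets of a given
Gaussian measure a half-space has the largest first moment.

Suppose that a set $Y$ lies in $\Omega\cap\{\varsigma\le-T\}$ or in
$\{\varsigma\ge T\}\setminus\Omega$, where $T>0$. Then $|Y|\le C\delta$ and
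$\langle1_Y,e^{\Delta/2}1_Y\rangle\le\Phi(-T)|Y|$. Hence
\begin{equation}\label{sparse}
\int|\widehat{1_Y}|^2(1+|q|^2)^{-1}dq\le o_T(1)\delta\quad\text{as }T\to\infty .
\end{equation}
For $T,T'\ge2$ we introduce
$$
D=\{\varsigma>T'\}\setminus\Omega,\qquad
\Omega_1=(\Omega\cap\{\varsigma>-2T\})\cup D,\qquad
V=3T^{-2}\chi1_{-2T<\varsigma<-T},
$$
and $\chi_1=1_{\Omega_1}$. Thus $\Omega_1$ is obtained by deleting the sparse part of
$\Omega$ and filling the sparse holes $D$.

{\em The sparse part of $\Omega$.} Let $\alpha$ be the piecewise linear function of
$\varsigma$ equal to $0$ for $\varsigma\ge-T$ and to $\pi/2$ for $\varsigma\le-2T$. Then
$$
\qq[u]\ge\qq[u\cos\alpha]+\qq[u\sin\alpha]-\int V|u|^2 .
$$
Put $Y=\Omega\cap\{\varsigma<-T\}$ and $G=(2+E-p^2)_+$. If $\qq[u]<\|u\|^2$, then
$\langle Gu,u\rangle>\|u\|^2$. So a space of such functions vanishing outside $Y$ has
dimension at most $\|G^{1/2}1_YG^{1/2}\|_2^2$. Since $G^{1/2}\le h(E)(1+p^2)^{-1}$ with
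an admissible $h$, this is $o_T(1)\delta$ by (\ref{sand}) and (\ref{sparse}).
Consequently, there is a finite dimensional space $X\subset H^1(\R^d)$ of functions
vanishing outside $\Omega\cap\{\varsigma>-2T\}$ such that
\begin{equation}\label{X}
N\le\dim X+o_T(1)\delta,\qquad\qq[u]<\int V|u|^2\quad\text{for }u\in X\setminus\{0\}.
\end{equation}

{\em Choice of the direction.} Each of the functions $\varphi=\chi,\chi_1,1_D,V$
satisfies $\delta(\varphi)\le C\delta$. We can therefore choose $y$ among the $d-1$
horizontal coordinates so that for all four of them
\begin{equation}\label{dir}
\int|\widehat\varphi|^2\frac{q_y^2}{1+|q|^2}\,dq\le\frac{C\delta}d .
\end{equation}

{\em Cylinders.} We divide the $y$-axis into intervals $I_j$ of length $L=d^{1/4}$. Let
$\psi_j^+(x')$ and $\psi_j^-(x')$ be the maximum and the minimum of $\psi$ over
$\overline{I_j}$. These functions are $1$-Lipschitz, and by (\ref{dir})
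$$
\sum_jL\int(\psi_j^+-\psi_j^-)^2dx'\le L^2\|\dot\psi\|^2\le C\delta .
$$
If $\psi_j^+>\theta$ and $\psi_j^-<1-\theta$ at $x'$, then either
$\psi_j^+-\psi_j^->\theta/2$, or $|\chi-\psi|>\theta/2$ on the whole segment
$I_j\times\{x'\}$. Hence
$\sum L|\{\psi_j^+>\theta,\ \psi_j^-<1-\theta\}|\le C_\theta\delta$.

By the coarea formula we can choose $A_j=\{\psi_j^+>\theta_j\}$ and
$Z_j=A_j\setminus\{\psi_j^->1-\theta_j'\}$, with $\theta_j/\Phi(-2T-1)$ and
$\theta_j'/\Phi(-T')$ in $(\frac12,1)$, so that
\begin{equation}\label{cyl}
\sum_j\big(L\Per A_j+|(I_j\times A_j)\setminus\Omega|\big)\le C_T\delta,\qquad
\sum_jL\ell_j\le C_{T,T'}\delta .
\end{equation}
Here $\ell_j=\Per A_j+\Per Z_j+|Z_j|$. Only finitely many $A_j$ are nonempty. The
cylinders $I_j\times A_j$ cover the set $\{\varsigma\ge-2T-1\}$, and $\varsigma>T'$ on
$I_j\times(A_j\setminus Z_j)$. Thus for every $y\in I_j$ the objects $A_j$, $Z_j$,
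$\chi_1(y,\cdot)$ and $V(y,\cdot)$ satisfy the assumptions of Proposition \ref{P1}. We
put $P(y)=1_{A_j}$ for $y\in I_j$, and denote the right-hand side of (\ref{strat}) by
$\mathcal W$.

\subsection{The gain from the boundary}

Here we prove that for $d\ge d(T,T',U_*)$
\begin{equation}\label{A}
\dim X\le\mathcal W-c_2\delta+C_2(|D|+T^{-2}\delta),
\end{equation}
where $c_2$ and $C_2$ depend only on $U_*$.

For $u\in X\setminus\{0\}$ and $\omega=\NN_\sigma^{-1}\dot u$, inequalities
(\ref{forward}) and (\ref{X}) give
\begin{equation}\label{start}
\|\omega\|^2+\sigma\ee[u]<\int\langle\mathcal F(y)u,u\rangle dy .
\end{equation}
We choose points $y_j\in I_j$, put $\RR_1(y)=\mathcal F(y)-\mathcal F(y_j)$ on $I_j$,
and apply Proposition \ref{P1} at $y_j$. Then we apply Lemma \ref{L2}, with
$s=\sigma/2$, to $\RR_0$ and to $\RR_1$. For $\RR_0$ the operator $B$ in that lemma
vanishes. We also impose the conditions $\Pi_j\Gamma_ju=0$ at both ends of each $I_j$.

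On $I_j$ the function $v=\LL_j^{1/2}J_ju$ satisfies $\dot v=(\Xi_j\LL_j^{1/2})^*\omega$,
since $\dot u=P\dot u$. At the ends it equals $\LL_j^{1/2}v_0$, where
$v_0=(\kappa^{1/2}u,0)$. To make $v$ continuous, we insert a unit interval at each end.
On it we join $\LL_j^{1/2}v_0$ to $v_0$ by the path $\LL_j^{r/2}v_0$, $0\le r\le1$.
There the equation of Lemma \ref{L1} holds with $\Xi=|\frac12\log\LL_j|^{1/2}$ and
$\omega=\pm\operatorname{sign}(\log\LL_j)\,\Xi v$, so that $\|\omega\|=\|\Xi v\|$.

Now (\ref{start}), Lemma \ref{L1}, (\ref{p1a})--(\ref{p1c}) and (\ref{cyl}) yield
\begin{align}
\pi\dim X\le{}&\sum_jL\Big(\tr\chi_1\kappa-c_1\|[g,\chi_1]\|_2^2+C\int V\,dx'\Big)
\Big|_{y=y_j}\label{glue}\\
&+C_\varepsilon\int\|w\RR_1w\|_1dy
+C_{T,T'}\big(o_\varepsilon(1)+C_\varepsilon L^{-1}\log^3n\big)\delta .\nonumber
\end{align}

We average this inequality over the points $y_j$. The operator $w\RR_1w$ is a sum of
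two terms $h\varphi h$. Here $\varphi$ is the difference of the sections of $V$ or of
$\chi_1$ at $y$ and $y_j$, so that $|\varphi|\le1_{Z_j}$, and $h(E)$ is a multiple of
$w1_{E>-24}$ or of $w1_{E>-R-8}$. Cut out of $h$ a small neighbourhood of $E=0$ and
denote the result, which is admissible, by $\tilde h$. By (\ref{point}) and the
tightness of $1_{Z_j}\tilde h$, for every $\eta>0$ this can be done so that
$$
\|h\varphi h\|_1\le\eta\ell_j+C_{\varepsilon,\eta}\ell_j^{1/2}\|\tilde h\varphi\tilde h\|_2 .
$$
We have $\min(1,L^2q_y^2)/(1+|q'|^2)\le CL^2q_y^2/(1+|q|^2)$. Hence, by (\ref{sand})
and (\ref{dir}), the average of $\int\|\tilde h\varphi\tilde h\|_2^2dy$ is at most
$C_{\varepsilon,\eta}d^{-1/2}\delta$. Choosing $\varepsilon$, $\eta$ and $d$ in this
order, we make the average of the second line of (\ref{glue}) less than $T^{-2}\delta$.
Thus
$$
\dim X\le\int_{\Omega_1}\varrho\,dx-\frac{c_1}\pi\mathcal M+CT^{-2}\delta,\qquad
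\mathcal M=\int\|[g,\chi_1]\|_2^2dy .
$$

Writing $\mathcal M$ in terms of the kernel of $g$, we see that
$\mathcal M\ge\mathcal V(\Omega_1)$. By (\ref{dens}), the ratio of
$\int\mathcal K(t,t')dt'$ to $\varrho(t)$ tends uniformly to an absolute constant as
$n\to\infty$. Therefore
$$
\mathcal V(\Omega)\le\mathcal M+C_0\int_{\Omega\triangle\Omega_1}\varrho\,dx
$$
with an absolute $C_0$. On the other hand, Lemma \ref{L3} and (\ref{dir}) give
$$
\mathcal M\ge c\big(\delta(\chi_1)-C\delta/d\big)\ge
c\big(\delta/3-|\Omega\triangle\Omega_1|\big),
$$
where $c$ may be decreased at will. We use one half of $\mathcal M$ and one half of
$\int_{\Omega\setminus\Omega_1}\varrho\,dx$ in each of these two estimates. This gives
(\ref{A}) with $c_0=\min(c_1/2\pi,1/2C_0)$.

\subsection{The gain from sparse holes}

Let us show that for any $T$ and $M\ge1$ there is $T'$ such that for large $d$
\begin{equation}\label{B}
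\dim X\le\mathcal W+C_T\delta-cM|D| .
\end{equation}
By $\vartheta$ we denote quantities which tend to zero as $T',d\to\infty$, the other
parameters being fixed. By (\ref{sparse}), (\ref{dir}) and (\ref{sand}),
\begin{equation}\label{dust}
\int|\widehat{1_D}|^2\frac{1+q_y^2}{1+|q|^2}\,dq\le\vartheta\delta,\qquad
\int\|h1_Dh\|_2^2dy\le\vartheta\delta\quad\text{for admissible }h .
\end{equation}

{\em Large frequencies in $y$.} Let $0\le\varphi\le1$ be a $1$-Lipschitz function equal
to $1$ for $\varsigma\ge-2T$ and to $0$ for $\varsigma\le-2T-1$. For
$u_0\in X\setminus\{0\}$ we now put
$$
u_1=1_{E>0,\,|p|>E+2}\,u_0,\qquad u=u_0-\varphi u_1/20 .
$$
Then $\|u_1\|,\|Eu_1\|\le\|\dot u_1\|$ and
$\qq(u_0,\varphi u_1)=\qq[u_1]\ge\frac78\|\dot u_1\|^2$. Moreover,
$$
\qq[\varphi u_1]=\|\partial_y(\varphi u_1)\|^2+\|u_1\nabla_{x'}\varphi\|^2
-\re\langle\varphi^2u_1,Eu_1\rangle\le6\|\dot u_1\|^2 .
$$
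So (\ref{X}) implies $\qq[u]+\|\dot u_1\|^2/20<2\int V|u|^2$.

Let $v=\kappa^{1/2}u$, $\omega=(1+1_-)^{-1}\dot u$ and $\Xi=(1+1_-)P\kappa^{1/2}$. Since
$u=Pu$ and $\dot u=P\dot u$, we obtain $\dot v=\Xi^*\omega$ and
\begin{equation}\label{crude}
\|\omega\|^2+\tfrac34\ee[u]+\tfrac1{20}\|\dot u_1\|^2<\|\Xi v\|^2
+\int\langle\RR_2u,u\rangle dy,
\end{equation}
where $\RR_2=P\kappa Q\kappa P+4\cdot1_{E>-16}V1_{E>-16}$. Lemma \ref{L4} with empty
$Z$, (\ref{point}) and (\ref{cyl}) give
$$
\int\|w\RR_2w\|_1dy\le C_T\delta,\qquad
\int\|\Xi\|_2^2dy\le\pi\int_\Omega\varrho\,dx+C_T\delta .
$$

{\em Use of the conditions on $D$.} Let $\mathcal S(y)$ be the spectral projector of
$1_D1_+1_D$ for $[0,\tau^2]$, and let $W=\mathcal S1_D1_+$. Then $\|W\|\le\tau$. By
(\ref{dust}) and Lemma \ref{L3},
\begin{equation}\label{W}
\int\|W\|_2^2dy\ge c|D|-\vartheta\delta .
\end{equation}
Put $\mathcal D=\ee[u]+\|\dot u_1\|^2$. We claim that if $\tau$ is small, and then $T'$
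and $d$ are large, then
\begin{equation}\label{pen}
M(\|Wu\|^2+\|W\dot u\|^2)\le\frac{\mathcal D}{20}+\int\langle\RR_3u,u\rangle dy,
\qquad\int\|w\RR_3w\|_1dy\le\delta .
\end{equation}

Let $\Theta=1_+(1-\zeta(|p|/(E+2)))$ and $u_2=(1-\Theta)u+u_1/20$. The function
$\Theta u+u_2$ and its $y$-derivative vanish almost everywhere on $D$. Furthermore,
$1_-u_2=1_-u$ and $\|1_+u_2\|+\|1_+\dot u_2\|\le C\|\dot u_1\|$. We introduce the Fourier
multipliers
$$
\mathfrak w=(E_0)_-+\frac{p_t^2}{1+(E_0)_+},\qquad
\Psi=\Big(\frac{1+p^2}{1+p^2+\mathfrak w}\Big)^{1/2}.
$$
Since $p_t^2\le E_0-E+U_*$, we have $\mathfrak w\le C(1+E_-)$. Therefore, for $0<s<1$,
$$
\|\Psi^{-1}\dot u_2\|^2+\|\Psi^{-1}(u_2-1_{-s<E<0}u)\|^2\le C\mathcal D/s .
$$
We multiply the two identities on $D$ by $1_D\Theta u$ and $1_D\Theta\dot u$. With
$Y_j=\Psi1_D\Theta p^j$ this gives
$$
\|1_D\Theta u\|^2+\|1_D\Theta\dot u\|^2\le
C(\mathcal D/s)^{1/2}(\|Y_0u\|+\|Y_1u\|)+\|1_D1_{-s<E<0}u\|^2 .
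$$
The sum $\|Wu\|^2+\|W\dot u\|^2$ is at most twice the left-hand side plus
$C\tau^2\mathcal D$. By (\ref{point}), the last term contributes at most
$CMs^{1/2}\delta$ to $\int\|w\RR_3w\|_1dy$.

It remains to estimate $Y_ju$. If $Y_j(y,y')$ is the operator kernel of $Y_j$, then
$$
\|Y_ju\|^2\le\pi\iint(1+|y-y'|^2)\|Y_j(y,y')u(y')\|^2dy\,dy'=:\int\langle\RR u,u\rangle dy' ,
$$
and $\int\|w\RR w\|_1dy'=\pi(\|Y_jw\|_2^2+\|[y,Y_j]w\|_2^2)$. The commutator with $y$
differentiates the multipliers in $p$, and $|\partial_p\Psi|\le\Psi$. The part $E<r$ of
$w$ contributes at most $Cr^{1/2}\delta$. The remaining part contributes at most
$C_r\|\Psi1_D(1+p^2)^{-1}h_0\|_2^2$ with $h_0$ from (\ref{h0}).

Under a shift of the frequency by $q$ we have $E_0'\le E_0+\theta^2$ and
$|q_z|^2\le2|E_0|+2(E_0')_-+4\theta^2$. Hence the shifted value of $\Psi^2$ is at most
$$
C(1+p^2)(1+|E_0|+\theta^2+p_t^2)\frac{1+q_y^2}{1+|q|^2} .
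$$
By (\ref{dens}) and (\ref{dust}), $\int\|w\RR w\|_1dy\le\vartheta\delta$. Now
(\ref{pen}) follows from Cauchy's inequality, if $s$ and $\tau$ are small in terms of
$M$.

{\em Counting.} We may assume that $M\tau^2\le1$. Put $\alpha=W\Xi$ and $\beta=Ww$.
Then $Wu=\beta v$, $W\dot u=W\omega$ and
$$
\alpha=W\kappa^{1/2}-\mathcal S1_D1_-P\kappa^{1/2}.
$$
We have $\int\|1_D1_-P\kappa^{1/2}\|_2^2dy\le\vartheta\delta$. Indeed, (\ref{nuP}) allows
us to replace $1_-$ by $h=1_{-r<E<0}$. Then we replace the tight operator
$1_-P\kappa^{1/2}$ by its finite rank approximation $Y$, and use (\ref{dust}) and
$\|1_DhY\|_2^2\le\|h1_Dh\|_2\|YY^*\|_2$.

Let $\alpha_\pm=(\alpha\pm\beta)/2$ and $0<r\le1/2$. Both $\alpha^*\alpha$ and
$\beta^*\beta$ are bounded from below by
$$
G=r\alpha_+^*\alpha_+-\frac r{1-r}\alpha_-^*\alpha_-,\quad\text{and}\quad
\tr G\ge r\re\tr\alpha\beta^*-2r^2\|\alpha_-\|_2^2 .
$$
For a small $r=r(U_*)$, (\ref{W}) and (\ref{point}) give
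$\int\tr G\,dy\ge c|D|-\vartheta\delta$.

We replace $\omega$ by $(1+MW^*W)^{1/2}\omega$ and $\Xi$ by
$\Xi_*=(1+MW^*W)^{-1/2}\Xi$. The equation for $v$ is preserved. Both $\Xi_*^*\Xi_*$ and
$\Xi^*\Xi-M\beta^*\beta$ are at most $\Xi^*\Xi-MG/2$. Hence (\ref{crude}), (\ref{pen})
and Lemmas \ref{L1} and \ref{L2} imply
$$
\pi\dim X\le\int\tr(\Xi^*\Xi-MG/2)\,dy+C_T\delta .
$$
Since $\mathcal V(\Omega)\le\int\|[g,\chi]\|_2^2dy\le C\delta$, this proves (\ref{B}).

\subsection{End of the proof}

We fix $T$ so large that (\ref{X}) and (\ref{A}) give
$N\le\mathcal W-c_2\delta/2+C_2|D|$. This implies (\ref{strat}) if
$|D|\le c_2\delta/2C_2$. Next, we fix $M$ so large that (\ref{X}) and (\ref{B}) imply
(\ref{strat}) if $|D|>c_2\delta/2C_2$. Then we choose $T'$ and finally $d$. All these
choices depend only on $U_*$. Theorem \ref{T2} is proved.

\section{Application to the hyperbolic space}\label{S6}

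Here we prove Theorem \ref{T1}. By exhaustion we may assume that $\Omega$ is bounded.
Let $N(\Lambda)$ be the actual number of eigenvalues less than $\Lambda$, where
$\Lambda>(d-1)^2/4$. Inequality (\ref{main}) follows from
\begin{equation}\label{goal}
N(\Lambda)\le L_d(\Lambda-d^2/8)^{d/2}\vol\Omega .
\end{equation}

\subsection{The case $\Lambda\le d^3/112$}

Put $d_1=(d-1)/2$. At the point $d_1^2+s^2$, the spectral function of $\mathbb H^d$ on
the diagonal has the differential $dL_d\,|\Gamma(d_1+is)/\Gamma(is)|^2ds$, see
\cite{He}. The squared quotient of Gamma functions equals
$$
\prod_{j=0}^{d_1-1}(s^2+j^2)\quad\text{for odd }d,\qquad
s\tanh(\pi s)\prod_{j=1/2}^{d_1-1}(s^2+j^2)\quad\text{for even }d .
$$
By the inequality between the arithmetic and geometric means, it is at most
$s(s^2+d_1^2/3)^{(d-2)/2}$. So for large $d$ the spectral function at a point $\tau$
does not exceed $L_d(\tau-d^2/7)_+^{d/2}$. Berezin's inequality in $\mathbb H^d$
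\cite{St}, which follows from the inequalities of Jensen and Bessel, now gives
$$
\sum_k(\tau-\Lambda_k)_+\le\frac{2L_d}{d+2}(\tau-d^2/7)^{1+d/2}\vol\Omega .
$$
Taking $\tau=\Lambda+2(\Lambda-d^2/7)/d$, we obtain
$$
N(\Lambda)\le eL_d(\Lambda-d^2/7)^{d/2}\vol\Omega\le
e^{1-d^3/(112\Lambda)}L_d(\Lambda-d^2/8)^{d/2}\vol\Omega .
$$
This proves (\ref{goal}) in the present case.

\subsection{Horospherical layers}

Let $\Lambda>d^3/112$. We use the half-space $t>0$ with the metric $t^{-2}dx^2$. Writing
functions as $t^{(d-2)/2}u$, we see that $N(\Lambda)$ is the negative index of the form
$$
\int_\Omega(|\nabla u|^2-\Lambda't^{-2}|u|^2)dx,\qquad\Lambda'=\Lambda-d(d-2)/4 .
$$
Put $t_*=(\Lambda'/\lambda)^{1/2}$ and $\gamma=n/t_*$. Then $\gamma^2=n^3/2\Lambda'$, so
that $0<\gamma\le8$ for large $d$. Let $H\ge40$ be a constant. In this section $c$ and
$C$ are absolute, and $o(1)\to0$ as $d\to\infty$ for fixed $H$, uniformly in $\gamma$.

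We cut the space at the heights $t_j=t_*e^{(j+\theta)H/n}$, where $j\in\mathbb Z$ and
$0\le\theta\le1$. At each cut we use the partition $\cos\alpha$, $\sin\alpha$, where
$\alpha$ varies linearly from $0$ to $\pi/2$ on the interval $|t-t_j|\le t_j/t_*$. Then
$N(\Lambda)$ is at most the sum of the indices in the overlapping layers.

The isometry $x\mapsto xt_*/t_j$ transforms the $j$th problem into that of
Sect.~\ref{S2} with $U=U_1+b$. Here $U_1=\lambda(t_*^2/t^2-1)$ and $0\le b\le1$.
Moreover, $b(t)=0$ if the distance $r(t)$ from $t$ to the two cuts exceeds $2$. The
layer has the thickness $(1+o(1))(H/\gamma+2)$. In its unit neighbourhood,
$U_1'=-(1+o(1))\gamma$ and $U_1''=o(1)\gamma^2$. We extend $U_1$ from there to $\R$ so
that
$$
|U_1|\le C_H,\qquad|U_1'|\le(1+o(1))\gamma,\qquad|U_1''|\le\gamma^2/100 .
$$
Thus Theorem \ref{T2} applies with $U_*$ depending only on $H$.

Let $\varrho_0=v_n^{-1}L_d(\lambda+U_1)^{d/2}=(1+o(1))e^{U_1}/4\pi$. In the layer, the
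measure $v_n\varrho_0dx$ is $L_d\Lambda'^{d/2}$ times the hyperbolic volume. Integration
over the horizontal frequencies gives
$$
\varrho(t)=v_n^{-1}L_{n+1}\lambda^{(n+1)/2}f_n(\mathcal T)(t,t),\qquad
f_n(\tau)=(1-\tau/\lambda)_+^{(n+1)/2}.
$$

\begin{lem}\label{L6}
In the layer,
\begin{gather}
\varrho\le(1+o(1))\big(e^{\gamma^2/10}+Ce^{-r(t)}\big)\varrho_0,\label{rho1}\\
\varrho\le\big(1+C_H(\gamma^2+r(t)^{-2})\big)\varrho_0\quad\text{if }r(t)\ge4 .\label{rho2}
\end{gather}
If $\gamma\le\gamma(H)$, then every open bounded subset $\Omega'$ of the layer satisfies
\begin{equation}\label{gain}
\mathcal V(\Omega')\ge c\gamma\int_{\Omega'}\varrho_0\,dx .
\end{equation}
\end{lem}

\begin{proof}
On the spectrum of $\mathcal T$ we have $f_n(\tau)\le(1+o(1))e^{-\tau}$. By the
Feynman--Kac formula,
$$
\varrho\le(1+o(1))\varrho_0\,\mathbb E\exp\Big(Y+\int_0^1b(t+B_s)ds\Big),\quad
Y=\int_0^1\big(U_1(t+B_s)-U_1(t)\big)ds,
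$$
where $B_s$ is the Brownian bridge with the variance $2s(1-s)$. We have
$\mathbb EY\le\gamma^2/600$. The squared Lipschitz constant of $Y$ in the
Cameron--Martin norm is at most $(1+o(1))\gamma^2/6$. The Gaussian concentration
inequality \cite{Le} gives
$$
\mathbb Ee^{j(Y-\mathbb EY)}\le\exp\big((1+o(1))j^2\gamma^2/12\big),\qquad j=1,2 .
$$
The bridge meets the support of $b$ with probability at most $2\exp(-(r(t)-2)_+^2)$.
Now (\ref{rho1}) follows from Cauchy's inequality.

To prove (\ref{rho2}), put $\eta=C(\gamma+1/r(t))$ and $\varphi(s)=U(t+s)-U(t)$. Then
$|\varphi(s)|\le\eta|s|$ and $|\varphi(s)+\varphi(-s)|\le\eta^2s^2$. For
$\re\mathfrak z=1$ we apply Duhamel's formula twice to $e^{-\mathfrak z\mathcal T}$,
keeping the free kernels on both sides. The first order term involves only the even
part of $\varphi$. In the second order term we use
$\|e^{-s\mathfrak z\mathcal T}\|\le C_H$ for $0\le s\le1$. This gives
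$$
\big|e^{-\mathfrak z\mathcal T}(t,t)-(4\pi\mathfrak z)^{-1/2}e^{\mathfrak zU(t)}\big|
\le C_H\eta^2|\mathfrak z|^4 .
$$
By Laplace inversion, $f_n(\tau)$ is the integral of $e^{-\mathfrak z\tau}$ over the
line $\re\mathfrak z=1$ with a density bounded by
$C\lambda^{1/2}|\mathfrak z|^{-\lambda}$. Integration yields (\ref{rho2}).

For (\ref{gain}), note that $U(t+s)-U_1(t)$ is bounded by $C_H$ and differs from
$b(t+s)$ by at most $2\gamma|s|$. At a large negative point, the resolvent kernels for
these two potentials decay exponentially. Hence their difference near $(t,t)$ tends to
zero with $\gamma$, uniformly in $b$. The same holds for powers of the resolvents and,
by approximation, for continuous compactly supported functions of the operators. We
apply (\ref{G}) to the potential $b$, for which the constants are absolute. Together
with (\ref{dens}), this gives $\mathcal K(t,t')\ge c\varrho_0(t)$ for $|t-t'|\le c$ and
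$\gamma\le\gamma(H)$. Therefore
$$
\mathcal V(\Omega')\ge c\int_0^c\!\!\int\varrho_0(t)\big(m(t+s)-m(t)\big)dt\,ds
=c\int_0^c\!\!\int m(t)\big(\varrho_0(t-s)-\varrho_0(t)\big)dt\,ds .
$$
It remains to use that $\varrho_0'\le-\gamma\varrho_0/2$ near the layer.
\end{proof}

\subsection{Summation over the layers}

We add the inequalities (\ref{strat}) for all layers and average over $\theta$. For a
fixed point of $\Omega$, the distance $r$ to the nearest cut is, up to the factor
$1+o(1)$, uniformly distributed on $[0,H/2\gamma]$. The point lies in two layers with
probability at most $C\gamma/H$. Put
$$
\mathcal Q=\frac{N(\Lambda)}{L_d\Lambda'^{d/2}\vol\Omega}.
$$

{\em Small $\gamma$.} We use (\ref{rho1}) for $r\le C_H+4$ and (\ref{rho2}) for larger
$r$. The terms depending on $r$, and the term $o(1)$ on the first range, have an
integral in $r$ bounded by an absolute constant when $d$ is large. Together with
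(\ref{gain}), this gives
$$
\mathcal Q\le1+C_H\gamma^2+C\gamma/H-c\gamma\quad\text{for }\gamma\le\gamma(H).
$$
We fix $H$ and then an absolute $\gamma_0>0$ so that $\mathcal Q\le1-c\gamma/2$ for
$\gamma\le\gamma_0$. Since $\Lambda-(d-1)^2/4=\Lambda'-1/4$ and
$$
\Big(1-\frac1{4\Lambda'}\Big)^{d/2}\ge1-\frac{C\gamma^2}{d^2},
$$
we obtain (\ref{goal}) with $(d-1)^2/4$ in place of $d^2/8$. This includes the last
assertion of Theorem \ref{T1}.

{\em The case $\gamma_0\le\gamma\le8$.} Here we drop $\mathcal V$, use only
(\ref{rho1}), and take a new constant $H$, large in terms of $\gamma_0$. For large $d$,
$$
\mathcal Q\le(1+o(1))\big(e^{\gamma^2/10}+C/H\big)\le e^{\gamma^2/9}.
$$
On the other hand, $(\Lambda-d^2/8)^{d/2}=\Lambda'^{d/2}e^{(1+o(1))\gamma^2/8}$. This
gives (\ref{goal}) and completes the proof of Theorem \ref{T1}.

\end{document}
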